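\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rem}[thm]{Remark}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\dif}{\partial}
\newcommand{\HOM}{\mathrm{HOM}}
\newcommand{\sym}{\mathrm{Sym}}
\newcommand{\NH}{\mathrm{NH}}
\newcommand{\mH}{\mathrm{H}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\gr}{\mathrm{gr}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\dU}{\dot{\mathcal{U}}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\X}{\mathbb{X}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\bh}{\mathbf{h}}
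\newcommand{\bz}{\mathbf{z}}

\title{A categorification of the quantum Frobenius sequence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For every symmetric Kac--Moody algebra and every prime $p$, the derived quotient of the $p$-DG Kac--Moody $2$-category with divided powers by the ideal of the small quantum group is identified with the derived Kac--Moody $2$-category with zero differential, as predicted by Qi. The factorization of the quantum group into a small and a classical part is lifted to a semiorthogonal decomposition.
\end{abstract}

\setcounter{tocdepth}{2}\tableofcontents

\section{Introduction}
Lusztig's quantum group at a root of unity is an extension of a classical enveloping algebra by the small quantum group. The projection onto the classical part is the quantum Frobenius map \cite[Chapter 35]{Lus}, \cite{McG}. At a $p$th root of unity it sends a divided power $E_i^{(a)}1_\lambda$ to a divided power of order $a/p$ when $p$ divides $a$ and $\lambda$, and to zero otherwise.

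Following Khovanov \cite{Kh}, quantum groups at a prime root of unity are categorified by means of $p$-differentials. Khovanov and Qi \cite{KQ} found these on simply-laced KLR algebras. For $\mathfrak{sl}_2$, Elias and Qi \cite{EQ1,EQ2} showed that the thin calculus $(\cU,\dif)$ categorifies the small quantum group, and that the thick calculus $(\dU,\dif)$ categorifies the big one. The main theorem of Qi \cite[Theorem 4.24]{Q2}, again for $\mathfrak{sl}_2$, identifies the subcategory $\D_{(p)}(\dU)$ generated by strands of thickness $p$ with the derived category of a regraded thin calculus $\cU^*$ with the zero differential $\dif_0$. Restriction to this subcategory induces the Frobenius map on Grothendieck groups. In \cite[Remark 4.26]{Q2} Qi predicts that the whole extension lifts to a sequence
\begin{equation}\label{eq-sequence}
\D(\cU,\dif)\hookrightarrow \D(\dU,\dif)\twoheadrightarrow \D(\dU/\!/\cU)\simeq \D(\cU^*,\dif_0),
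\end{equation}
and that such a quotient lifts the Frobenius map in every simply-laced type.

We construct \eqref{eq-sequence} for every symmetric Kac--Moody algebra and every prime (Theorem \ref{thm-main}). All functors in it respect composition of $1$-morphisms, and the quotient functor has a fully faithful section with the same property. We also describe the middle term on weights divisible by $p$. It has a semiorthogonal decomposition whose pieces are tensor products of the small $2$-category with the thickness-$p$ one (Theorem \ref{thm-steinberg}). For the pieces to generate we assume $p>-a_{ij}$, which always holds in simply-laced type.

Here is the plan of the paper. Section \ref{sec-formal} contains the main new tool, a formality theorem. The thickening functor of \cite{Q2} respects the defining relations only in slash cohomology, and an isomorphism of cohomology does not by itself produce an equivalence of derived $2$-categories. We obtain the equivalence by moving the differential in the family of vector fields $(x+t)^2\frac{d}{dx}$ and taking global sections over the projective $t$-line (Theorem \ref{thm-formal}). This family is the nilpotent conic for the $\mathfrak{sl}_2$-symmetry discovered by Elias and Qi \cite{EQ3}. Grlj and Lauda \cite{GL} construct a Witt algebra symmetry of this kind in simply-laced type.

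In Section \ref{sec-calculus} we set up the thick calculus in symmetric type and filter its $2$-morphism spaces by matchings. The filtration is a version of the Mackey filtration, and of the downfree filtration of KLR algebras in \cite{EQ3}. Proposition \ref{prop-vanish} gives three planar criteria for a subquotient to be acyclic. They replace the use of canonical bases in rank one.

Section \ref{sec-frob} proves the two theorems. The functor $\Theta$ used there is Qi's, with colours added, and the rank-one steps in Proposition \ref{prop-theta} follow \cite{Q2}.

We do not compute the full Grothendieck rings of these derived categories in higher rank. Corollary \ref{cor-K0} states what our results give on that level.

\section{Conics of $p$-differentials}\label{sec-formal}
This section proves the formality theorem and checks its hypothesis for symmetric polynomials.

\paragraph{Conventions.} The ground field $\Bbbk$ has characteristic $p>0$. The variable $t$ has degree two. Grading shifts are usually omitted from formulas.

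\subsection{Slash-zero formal $p$-DG $2$-categories}
\paragraph{Slash cohomology.} For a vector space $M$ with an operator $\dif$ such that $\dif^p=0$, put
\[
\mH(M)=\mH_{/0}(M)=\ker\dif/\operatorname{im}\dif^{p-1}.
\]
We call $M$ \emph{acyclic} if $\mH(M)=0$, or equivalently if $M$ is free over $\Bbbk[\dif]/(\dif^p)$. Acyclicity passes to direct sums, summands, increasing unions, and tensor products with arbitrary $\Bbbk[\dif]/(\dif^p)$-modules. If two terms of a short exact sequence are acyclic, so is the third. A \emph{$p$-complex} is a graded such space with $\deg\dif=2$.

\paragraph{Derived $2$-categories.} In a \emph{$p$-DG $2$-category} $\cC$, the spaces $\HOM(X,Y)$ of $2$-morphisms are $p$-complexes, and $\dif$ is a derivation for both compositions. Applying $\mH$ gives a graded $2$-category $\mH(\cC)$. We write $\D(\cC)$ for the family of derived categories \cite{Q1} of the Hom-categories of $\cC$. Modules are contravariant, and a $1$-morphism is identified with the module it represents. These modules are compact generators, and the graded space of maps $X\to Y$ in $\D(\cC)$ is $\mH(\HOM(X,Y))$. Triangulated subcategories are always taken to be closed under summands and grading shifts, and hence under tensoring with finite-dimensional $p$-complexes.

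We use the following enhancement. The compact part $\D^c(\cC)$ is the stable $\infty$-category obtained from finite cell modules by inverting homotopy equivalences and splitting idempotents, and $\D(\cC)$ is its Ind-completion. Horizontal composition, tensoring with finite-dimensional $p$-complexes, and induction along $p$-DG $2$-functors are defined on finite cell modules and preserve homotopy equivalences. They therefore pass to the enhancement \cite[\S4.1.7]{Lur}. A \emph{functor of derived $2$-categories} is an exact functor of enhancements that is coherently compatible with the first two operations.

\paragraph{Conic complexes.}
\begin{defn}
A \emph{conic complex} is a graded vector space $M$ with operators $\dif,\bh,\bz$ of degrees $2,0,-2$ such that
\[
\dif_t=\dif+t\bh+t^2\bz
\]
satisfies $\dif_t^p=0$ on $M[t]$. It is \emph{totally acyclic} if it is acyclic for each of $\dif$, $\dif+\bh+\bz$ and $\bz$. It is \emph{pure} if it has a graded subspace $M_0$, killed by $\dif_t$, such that $M/M_0$ is totally acyclic. A \emph{conic $2$-category} is a $p$-DG $2$-category whose $\HOM$ spaces are conic complexes, with $\bh$ and $\bz$ derivations for both compositions.
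\end{defn}

Tensor products of conic complexes are formed by the Leibniz rule. To a conic complex $M$ we attach three $p$-complexes with differential $\dif_t$:
\[
M^+=M[t],\qquad M^\circ=M[t^{\pm1}],\qquad M^-=\{m\in M[t^{-1}] : \dif_t^jm\in M[t^{-1}]\text{ for all }j\}.
\]
Let $\mathrm{ev}_0:M^+\to M$ be the constant term. The constant term of $m\in M^-$ is killed by $\bz$, as the coefficient of $t^2$ in $\dif_tm$ shows. This gives a map
\[
\mathrm{ev}_\infty:M^-\longrightarrow \mH_\infty(M):=\ker\bz/\operatorname{im}\bz^{p-1}.
\]
We give $\mH_\infty(M)$ the zero differential.

\begin{lem}\label{lem-glue}
Let $M$ be pure. The inclusions
\[
M_0[t]\subset M^+,\qquad M_0[t^{\pm1}]\subset M^\circ,\qquad M_0[t^{-1}]\subset M^-
\]
are quasi-isomorphisms. The maps $\mathrm{ev}_0$ and $\mathrm{ev}_\infty$ commute with the differentials and restrict to quasi-isomorphisms on $M_0$.
\end{lem}
\begin{proof}
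Put $L=M/M_0$. Setting $t=1$ identifies each graded piece of $L[t^{\pm1}]$ with the even or the odd part of $L$, and identifies $\dif_t$ with $\dif+\bh+\bz$. So $L[t^{\pm1}]$ is acyclic. The quotient $L[t^{\pm1}]/L[t]$ is an increasing union of iterated extensions of $(L,\dif)$, so it is acyclic too. Hence $L[t]$ is acyclic. This proves the claims about $M^+$ and $M^\circ$, and those about $\mathrm{ev}_0$ are clear.

Now put $s=t^{-1}$ and $\dif'=s^2\dif_t=\bz+s\bh+s^2\dif$. The same argument, with $(L,\bz)$ in place of $(L,\dif)$, shows that $L[s]$ is acyclic for $\dif'$. Let $R=\Bbbk[s,\dif']/(\dif'^p)$, and consider the exact sequence of graded $R$-modules
\[
0\to \Bbbk[s]\otimes L[s]\xrightarrow{\,s\otimes1-1\otimes s\,}\Bbbk[s]\otimes L[s]\to L[s]\to0 .
\]
On the first two terms $s$ acts through the first factor and $\dif'$ through the second, so these terms are free over $R$. The sequence splits over $\Bbbk[s]$. Free $R$-modules are coinduced from $\Bbbk[s]$, so it splits over $R$. Thus $L[s]$ is projective, and there is a decomposition of graded $R$-modules
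\[
M[s]=M_0[s]\oplus K,\qquad K\cong L[s].
\]
It follows that $M^-=M_0[s]\oplus K^-$, where $K^-=\{k\in K:\dif'^jk\in s^{2j}K\text{ for all }j\}$.

If $k\in K^-$ and $\dif_tk=0$, write $k=\dif'^{p-1}k'$ with $k'\in K$. Then $s^{2p-2}k'$ lies in $K^-$, and $\dif_t^{p-1}$ sends it to $k$. So $K^-$ is acyclic.

Finally, $M=M_0\oplus K/sK$ compatibly with $\bz$, and the second summand is acyclic for $\bz$. Hence $M_0\cong\mH_\infty(M)$, and $\mathrm{ev}_\infty$ kills $K^-$. Since $\dif_tM^-\subset K^-$, we get $\mathrm{ev}_\infty\dif_t=0$.
\end{proof}

\begin{thm}\label{thm-formal}
Let $\cC$ be a conic $2$-category whose $\HOM$ spaces are all pure. Then there is an equivalence of derived $2$-categories
\[
\D(\cC,\dif)\simeq\D(\mH(\cC),\dif_0)
\]
that preserves the representable modules and induces the identity on $\mH(\cC)$.
\end{thm}
The subspaces $M_0$ need not be closed under composition.
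\begin{proof}
The constructions $M^+,M^\circ,M^-,\mH_\infty(M)$ and the maps between them do not involve $M_0$. They are functorial, and by the Leibniz rule they are compatible with products. So we have strict $p$-DG $2$-functors
\[
\cC\xleftarrow{\ \mathrm{ev}_0\ }\cC^+\longrightarrow\cC^\circ\longleftarrow\cC^-\xrightarrow{\ \mathrm{ev}_\infty\ }\mH_\infty(\cC),
\]
all equal to the identity on objects and $1$-morphisms. Form the homotopy fibre product
\[
\D^c(\cC^+)\times_{\D^c(\cC^\circ)}\D^c(\cC^-).
\]
It inherits horizontal composition and the action of $p$-complexes \cite[\S3.2.2]{Lur}. Each $1$-morphism of $\cC$ defines an object of it. The subcategory $\mathcal G$ generated by these objects is closed under composition. Induction along the two evaluations gives functors of derived $2$-categories
\begin{equation}\label{eq-roof}
\D^c(\cC)\longleftarrow\mathcal G\longrightarrow\D^c(\mH_\infty(\cC)).
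\end{equation}

Let $M=\HOM(X,Y)$. Maps from $X$ to the shifts of $Y$ in $\mathcal G$ are computed by the homotopy fibre product of the $p$-complexes $M^+\to M^\circ\leftarrow M^-$. The natural map from $M_0$ to this fibre product is a quasi-isomorphism, by Lemma \ref{lem-glue} and the exactness of
\[
0\to M_0\to M_0[t]\oplus M_0[t^{-1}]\to M_0[t^{\pm1}]\to0 .
\]
By the last sentence of that lemma, both functors in \eqref{eq-roof} are fully faithful on generators. Their images contain generators, so they are equivalences. On representable modules they identify $\mH(\cC)$ with $\mH_\infty(\cC)$ as $2$-categories. Passing to Ind-completions finishes the proof.
\end{proof}

\begin{rem}
For a single Hom-category the fibre product has a strict model. Let $J$ have basis $j_1,\dots,j_{p-1}$, with $\dif j_r=j_{r+1}$ and $j_p=0$. Use the triangular matrices
\[
\begin{pmatrix}M^+&M^\circ\otimes J\\0&M^-\end{pmatrix},\qquad \dif(e_{11})=j_1=-\dif(e_{22}).
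\]
The evaluations on the two diagonal entries form a roof of quasi-isomorphisms. So the endomorphism algebra of any finite sum of $1$-morphisms of $\cC$ is slash-zero formal in the sense of \cite{Q2}.

The definition of $M^-$ is modelled on the d\'ecalage of Berthelot and Ogus \cite[\S8]{BO}. The idea of spreading a module over the projective variety of $p$-nilpotent operators comes from Friedlander and Pevtsova \cite{FP}.
\end{rem}

\subsection{Symmetric polynomials}
Let $\sym_m$ be the symmetric polynomials in variables $x_1,\dots,x_m$ of degree two, with $\dif_t(x_r)=(x_r+t)^2$. For $c\in\mathbb F_p$ let $\cS_m(c)=\sym_m\cdot v$, where $\dif_tv=c(e_1+mt)v$. In one variable,
\begin{equation}\label{eq-onevar}
\dif_t(x^kv)=\bigl((k+c)x^{k+1}+(2k+c)tx^k+kt^2x^{k-1}\bigr)v .
\end{equation}
Thus $\dif^p=0$. Also $\dif_t^p=0$, because $\dif_t$ is conjugate to $\dif$ under $x\mapsto x+t$. The Vandermonde determinant satisfies $\dif_t\Delta=(m-1)(e_1+mt)\Delta$. Multiplication by it is therefore an isomorphism of conic complexes
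\begin{equation}\label{eq-wedge}
\cS_m(c)\cong{\textstyle\bigwedge^m}\cS_1(c-m+1),\qquad \pi_\alpha\mapsto x^{\alpha_1+m-1}\wedge\dots\wedge x^{\alpha_m},
\end{equation}
where $\pi_\alpha$ is the Schur polynomial.

For $n\ge m$ let $V_{m,n}\subset\cS_m(m-n)$ be the span of the $\pi_\alpha$ with $\alpha$ inside an $m\times(n-m)$ rectangle. Put $V_{m,n}=0$ for $n<m$. By \eqref{eq-onevar} and \eqref{eq-wedge}, this is the subcomplex $\bigwedge^m\langle1,x,\dots,x^{n-1}\rangle$. As in \cite{Q2}, a partition is called \emph{Lima} if it arises from another partition by replacing each box with a $p\times p$ square. For $\dif$ alone, the next lemma is contained in \cite{EQ2,Q2}.

\begin{lem}\label{lem-lima}
Let $M$ be $\cS_m(m)$, or $V_{m,n}$ with $p\mid n$. If $p\nmid m$, then $M$ is totally acyclic. If $p\mid m$, then the Lima Schur polynomials in $M$ are killed by $\dif_t$, and the other Schur polynomials span a totally acyclic subcomplex.
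\end{lem}
\begin{proof}
By \eqref{eq-onevar}, $\cS_1(1)$ is the direct sum of the subcomplexes $J_l=\langle x^{lp},\dots,x^{lp+p-1}\rangle$, each isomorphic to $J_0$. On $J_0$ both $\dif$ and $\bz$ are single Jordan blocks of size $p$. So is $\dif+\bh+\bz$, which is conjugate to $\dif$ under $x\mapsto x+1$.

By \eqref{eq-wedge}, $M$ is a direct sum of complexes $\bigotimes_l\bigwedge^{m_l}J_l$ with $\sum m_l=m$. If $0<m_l<p$, then $\bigwedge^{m_l}J_l$ is a summand of $J_l^{\otimes m_l}$, so the tensor product is totally acyclic. The remaining summands have all $m_l\in\{0,p\}$. They are one-dimensional and correspond to the Lima partitions.
\end{proof}

In $p$ variables, the Lima Schur polynomials are the powers of $y:=e_p^p$.

\begin{cor}\label{cor-sym}
Give the symmetric functions $\sym=\Bbbk[h_1,h_2,\dots]$ the derivation
\begin{equation}\label{eq-h}
\dif_th_k=(k+1)h_{k+1}-h_1h_k+2kt\,h_k+(k-1)t^2h_{k-1}.
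\end{equation}
Then the Lima Schur functions are killed by $\dif_t$, and the other Schur functions span a totally acyclic subcomplex. The algebra $\mH(\sym)$ is polynomial on the classes of $\pi_{((lp)^p)}$, $l\ge1$.
\end{cor}
\begin{proof}
Formula \eqref{eq-h} holds in $\sym_m=\cS_m(m)$ whenever $p\mid m$. By \eqref{eq-wedge}, $\dif$ then adds a box to a partition and $\bz$ removes one, each with coefficient the content of the box, while $\bh$ is the degree. These rules do not depend on $m$, so they hold in $\sym$. The first box of row $m+1$ has content $-m=0$ in $\Bbbk$. Hence the partitions with at most $m$ rows span a subcomplex isomorphic to $\cS_m(m)$. Taking the union over $m$ proves the first claim.

The quotient map $\sym\to\Bbbk[h_p,h_{2p},\dots]$ kills the image of $\dif$. By the Jacobi--Trudi formula it sends $\pi_{((lp)^p)}$ to $h_{lp}^p$. So these classes are algebraically independent. They generate, because the Lima partitions give $\mH(\sym)$ the graded dimension of a polynomial ring with one generator in each degree $2lp^2$.
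\end{proof}

\section{Thick calculus in symmetric type}\label{sec-calculus}
Fix a finite quiver without loops, with vertex set $I$ and $d_{ij}$ arrows from $i$ to $j$. Put $a_{ij}=2\delta_{ij}-d_{ij}-d_{ji}$. Let $\X$ be a weight lattice for this Cartan matrix, with linearly independent simple roots $\alpha_i$ and linearly independent coroots $\alpha_i^\vee$. Write $\lambda_i=\langle\alpha_i^\vee,\lambda\rangle$ and
\[
\X^*=\{\lambda\in\X: p\mid\lambda_i\text{ for all }i\}.
\]
Diagrams are read from bottom to top and from right to left. Strands for $\E_i$ point up.

\subsection{Thin and thick calculus}
\paragraph{Thin calculus.} The KLR algebra acts faithfully on $\bigoplus_{\mathbf i}\Bbbk[x_1,\dots,x_k]v_{\mathbf i}$ \cite{KL2,Rou}. Dots act by the variables. If $s$ exchanges $x_1$ and $x_2$, a crossing acts locally by
\begin{equation}\label{eq-poly}
\tau(gv_{ii})=\frac{g-sg}{x_1-x_2}v_{ii},\qquad \tau(gv_{ij})=(x_1-x_2)^{d_{ji}}s(g)v_{ji}\quad(i\ne j).
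\end{equation}

\begin{defn}[{\cite{KL3,Rou}}]\label{def-U}
The graded $2$-category $\cU$ has objects $\lambda\in\X$. Its $1$-morphisms are words in the letters $\E_i\one_\lambda:\lambda\to\lambda+\alpha_i$ and $\F_i\one_\lambda:\lambda\to\lambda-\alpha_i$. Its $2$-morphisms are generated by $x$ and $\tau$, subject to the KLR relations, and by the unit $\eta:\one_\lambda\to\E_i\F_i\one_\lambda$ and counit $\epsilon:\F_i\E_i\one_\lambda\to\one_\lambda$ of an adjunction. Their degrees are $2$, $-a_{ij}$, $1-\lambda_i$ and $1+\lambda_i$.

Let $\sigma:\F_j\E_i\to\E_i\F_j$ be the mate of $\tau$. One inverts $\sigma$ for $i\ne j$. With $n=\lambda_i$, one also inverts
\begin{align*}
(\sigma,\eta,x\eta,\dots,x^{n-1}\eta)&:\F_i\E_i\one_\lambda\oplus\one_\lambda^{\oplus n}\to\E_i\F_i\one_\lambda&&(n\ge0),\\
(\sigma,\epsilon,\epsilon x,\dots,\epsilon x^{-n-1})&:\F_i\E_i\one_\lambda\to\E_i\F_i\one_\lambda\oplus\one_\lambda^{\oplus(-n)}&&(n\le0).
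\end{align*}
\end{defn}

By \cite{Br,BHLW} there is a second adjunction $\eta':\one\to\F_i\E_i$, $\epsilon':\E_i\F_i\to\one$, which can be scaled so that diagrams are isotopy invariant. We divide each dotted bubble by the nonzero value of the degree-zero bubble of the same orientation. Let $g_{i,k}$ be the resulting $i$-coloured bubble of degree $2k$, taken clockwise if $\lambda_i\ge0$ and counterclockwise otherwise. Let $\beta_i$ be the clockwise bubble of degree two, which is minus the counterclockwise one. The bubble slide across an upward $j$-strand reads
\begin{equation}\label{eq-slide}
\beta_i^{\mathrm{left}}=\beta_i^{\mathrm{right}}+a_{ij}x .
\end{equation}
A diagram is \emph{reduced} if it has no closed components or self-crossings, and any two strands cross at most once.

\begin{thm}[Khovanov--Lauda \cite{KL3}, Webster {\cite[Theorem A]{Web}}]\label{thm-basis}
The algebra $\Lambda_\lambda=\HOM(\one_\lambda,\one_\lambda)$ is polynomial on the $g_{i,k}$, $k\ge1$. For each matching of the endpoints of two words $X\one_\lambda$ and $Y\one_\lambda$, choose a reduced diagram and a point on each strand. These diagrams, with arbitrary dots at the chosen points, form a $\Lambda_\lambda$-basis of $\HOM(X,Y)$. The Karoubi envelope of $\cU$ categorifies Lusztig's idempotented $\mathbb Z[v^{\pm1}]$-form.
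\end{thm}

The spanning argument \cite[Proposition 3.11]{KL3} rewrites a diagram with $k$ crossings using basis elements with at most $k$ crossings.

Following \cite{KQ,EQ1}, define
\begin{gather*}
\dif x=x^2,\qquad \dif\tau_{ii}=-x_1\tau-\tau x_2,\qquad \dif\tau_{ij}=-a_{ij}x_1\tau\quad(i\ne j),\\
\dif\eta=(1-\lambda_i)x\eta,\qquad \dif\epsilon=(1+\lambda_i)\epsilon x .
\end{gather*}
The first line is the commutator with the differential on the polynomial representation given by
\begin{equation}\label{eq-vac}
\dif v_{\mathbf i}=\sum_{r<r'}(d_{i_{r'}i_r}-\delta_{i_ri_{r'}})\,x_rv_{\mathbf i}.
\end{equation}
It therefore respects the KLR relations. In each zigzag relation the coefficients from the cup and the cap cancel. A derivation extends uniquely to inverses, so $\dif$ is well defined on $\cU$. The derivation $\dif^p$ kills the generators, so it is zero.

\paragraph{Thick calculus.} The $2$-category $\dU$ has as $1$-morphisms the words in the letters $\E_i^{(a)}$ and $\F_i^{(a)}$, where $a\ge1$ is the \emph{thickness}. These letters are the images in $\E_i^a$ and $\F_i^a$ of the homogeneous primitive nilHecke idempotents used in \cite{EQ2}. If $e_X$ is the idempotent of a word $X$, the differential of $\phi:X\to Y$ is $e_Y\dif(\phi)e_X$. A word is \emph{thin} if all its letters have thickness one.

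For each $i$ we have the splitters, mergers, cups and caps of \cite{KLMS}, and a strand of thickness $a$ can be decorated by $\sym_a$. An upward crossing of one colour is a merger followed by a splitter. One of two colours is the cable of the thin crossing. Other orientations are obtained by rotation. We keep the names $\eta,\epsilon,\eta',\epsilon',\sigma$ for thick strands. On the polynomial representation, a splitter acts as the inclusion $\sym_{a+b}\subset\sym_a\otimes\sym_b$. A merger sends $g$ to the sum over shuffles of $g/\prod_{r,r'}(x_r-x'_{r'})$.

The differential of each of these diagrams is a combination of copies of the same diagram, with $e_1$ placed on a strand or $\beta_i$ placed in a region. We call the coefficient of $e_1$ on a strand its \emph{twist}. At a crossing, the coefficients on the two halves of a strand are added, and bubbles are first moved to the right by \eqref{eq-slide}.

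\begin{lem}\label{lem-rules}
The twists are as follows.
\begin{enumerate}
\item[(i)] At an upward splitter, each branch has twist minus the total thickness to its right. At an upward merger, it has twist minus the total thickness to its left.
\item[(ii)] At an upward crossing of colours $i,j$, the strand from lower left to upper right has twist zero. If its thickness is $a$, the other strand has twist $-a\,a_{ij}$.
\item[(iii)] For downward strands, (i) and (ii) hold with left and right exchanged. At a crossing of an upward with a downward strand, both twists are zero.
\item[(iv)] For thickness $a$, colour $i$ and outer weight $\mu$, the twists of $\eta,\epsilon,\eta',\epsilon'$ are $a-\mu_i$, $a+\mu_i$, $a$, $a$.
\end{enumerate}
The only bubble terms are $a\beta_i$ outside $\eta'$ and $-a\beta_i$ outside $\epsilon'$.
\end{lem}
\begin{proof}
On diagrams of one colour, $\dif$ is the differential of \cite{EQ1,EQ2}. Parts (i) and (iv) are the formulas of \cite{EQ2}. Part (ii) follows from (i) if $i=j$, and from the thin formula if $i\ne j$.

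For an upward word $A$, let $\theta_A$ be the linear form by which $\dif$ multiplies the nested caps $\epsilon$ on $A$. The rotation $g^*$ of $g:A\to B$ satisfies $\dif(g^*)=(\dif g+\theta_Bg-g\theta_A)^*$. With (iv), this gives the downward rules.

For $\sigma:\F_j^{(b)}\E_i^{(a)}\one_\lambda\to\E_i^{(a)}\F_j^{(b)}\one_\lambda$, only the $j$-strand is affected. The cup, the crossing and the cap contribute $b-\lambda_j$, $-a\,a_{ij}$ and $\lambda_j-b+a\,a_{ij}$, which sum to zero. The opposite sideways crossing is built from $\eta'$, an upward crossing and $\epsilon'$. These contribute $-b\,a_{ij}$ to the $i$-strand, $2b$ to the $j$-strand, and the bubbles $b(\beta_j^{\mathrm{left}}-\beta_j^{\mathrm{right}})$. All terms cancel by \eqref{eq-slide}.
\end{proof}

In particular $\dif^p$ kills splitters and mergers, so $\dU$ is a $p$-DG $2$-category. For $i\ne j$, nilHecke elements slide freely through crossings, so the thick $\sigma$ is an invertible cocycle. For $i=j$, keeping the two halves of the downward strand apart in the computation above gives
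\begin{equation}\label{eq-sigma}
\dif\sigma=N(\sigma e_1-e_1\sigma),\qquad N=\lambda_i+a-b .
\end{equation}

\begin{prop}[{\cite{KLMS,EQ1,EQ2}}]\label{prop-rankone}
Fix a colour $i$, omit it from the notation, and put $N=\lambda_i+a-b$.
\begin{enumerate}
\item[(i)] As $p$-DG modules, $\E^{(a)}\E^{(b)}\cong\E^{(a+b)}\otimes V_{a,a+b}$ and $\F^{(b)}\F^{(a)}\cong\F^{(a+b)}\otimes V_{a,a+b}$.
\item[(ii)] Let $N\ge0$. Apply $\sigma$, insert a cup $\eta$ of thickness $j$ decorated by $\pi_\alpha$ between the two strands, and merge on both sides. Ignoring differentials, this gives an isomorphism
\[
\bigoplus_{j\ge0}\F^{(b-j)}\E^{(a-j)}\one_\lambda\otimes V_{j,N}\longrightarrow\E^{(a)}\F^{(b)}\one_\lambda .
\]
The summands indexed by the pairs $(j,\alpha)$ are the subquotients of a filtration by $p$-DG submodules. If $p\mid N$, the isomorphism commutes with differentials.
\item[(iii)] Let $N\le0$. The same holds for the map from $\F^{(b)}\E^{(a)}\one_\lambda$ to $\bigoplus_j\E^{(a-j)}\F^{(b-j)}\one_\lambda\otimes V_{j,-N}^*$ that is built from splitters, a decorated cap $\epsilon$, and $\sigma$.
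\item[(iv)] The modules $\E\F\one_\lambda$, $\F\E\one_\lambda$ and $\one_\lambda\otimes V$ are the vertices of a distinguished triangle, where $V$ is a $p$-complex of dimension $|\lambda_i|$.
\end{enumerate}
\end{prop}
\begin{proof}
The isomorphisms are those of \cite{KLMS}. In (i) they are given by decorated splitters, and in (ii) and (iii) by Sto\v{s}i\'c's formula. The filtrations are constructed in \cite{EQ2}; see also \cite[Proposition 5.7]{KQS}. The maps in (i) commute with $\dif$ by Lemma \ref{lem-rules}. In (ii), the cup and the two mergers give the $j$-strand the twist
\[
j-\lambda_i+2(b-j)-(a-j)-(b-j)=j-N,
\]
which is the twist defining $V_{j,N}$. If $p\mid N$, then $\dif\sigma=0$ by \eqref{eq-sigma}, so the map commutes with $\dif$. In (iii) the corresponding twist is $j+N$. For (iv) take $a=b=1$. Then \eqref{eq-sigma} says that $\dif\sigma$ is a multiple of $N\eta\epsilon$, so (ii) or (iii) gives a short exact sequence with the three stated terms.
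\end{proof}

\paragraph{The conic structure.} The substitution $x\mapsto x+t$, fixing $\tau,\eta,\epsilon$, preserves the KLR relations. It changes the maps inverted in Definition \ref{def-U} by unitriangular matrices. So it defines a homogeneous automorphism $T$ of $\cU[t]$ that is the identity modulo $t$.

For the idempotent $e$ of a thick letter, $eT(e)e$ is an element of $\sym_a[t]\,e$ of degree zero, so it equals $e$. Likewise $T(e)eT(e)=T(e)$. Hence $\phi\mapsto e_YT(\phi)e_X$ extends $T$ to an automorphism of $\dU[t]$. Splitters, mergers, cups, caps and two-coloured crossings have minimal degree in their $\HOM$ spaces, so $T$ fixes them.

Put $\dif_t=T\dif T^{-1}$. Then $\dif_tx=(x+t)^2$. On the diagrams just listed, $\dif_t$ is given by Lemma \ref{lem-rules} with $e_1$ and $\beta_i$ replaced by
\[
T(e_1)=e_1+at,\qquad T(\beta_i)=\beta_i+\mu_it .
\]
Thus $\dif_t$ has degree at most two in $t$ on generators, and $\dU$ is a conic $2$-category.

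\begin{lem}\label{lem-bubbles}
For $\lambda\in\X^*$, the assignment $g_{i,k}\mapsto h_k$ identifies $\Lambda_\lambda$ with $\sym^{\otimes I}$, with the derivation \eqref{eq-h} on each factor.
\end{lem}
\begin{proof}
The bubble $g_{i,k}$ carries $k-1$ dots modulo $p$. For either orientation, its cup and cap together contribute $2(x+t)-g_{i,1}$ to $\dif_t$. Adding the contribution of the dots gives \eqref{eq-h}.
\end{proof}

\subsection{Matchings}
Write a word $X$ at the bottom of a rectangle and a word $Y$ at the top. A \emph{matching} $M$ is a collection of \emph{bands}. A band $u$ has a thickness $m_u\ge1$ and joins two letters of the same colour, consistently with their orientations. Two letters are joined by at most one band, and the thicknesses of the bands at a letter add up to the thickness of that letter.

A diagram $D_M$ for $M$ splits each letter into its bands and joins these in a reduced way, so that bands sharing a letter do not cross. We draw through-bands without critical points, and the other bands with one. The latter are \emph{of type} $\eta,\eta',\epsilon$ or $\epsilon'$ accordingly. A band is \emph{divisible} if $p\mid m_u$.

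\begin{prop}\label{prop-filt}
Choose a diagram $D_M$ for each matching. Then $\HOM(X\one_\lambda,Y\one_\lambda)$ has a finite filtration by conic subcomplexes, with associated graded $\bigoplus_M\gr_M$, where $\gr_M$ is free on $D_M$ over $\bigotimes_u\sym_{m_u}\otimes\Lambda_\lambda$. As a conic complex,
\[
\gr_M\cong\bigotimes_u\cS_{m_u}(c_u)\otimes\Lambda_M .
\]
Here $c_u$ is the sum of the twists along $u$ after all bubbles have been moved to the right, and $\Lambda_M$ is $\Lambda_\lambda$ with its differential twisted by those bubbles.
\end{prop}
\begin{proof}
Let $\bar X,\bar Y$ be the thin words underlying $X,Y$. The tensor product $\NH$ of the nilHecke algebras of all letters acts on $\HOM(\bar X,\bar Y)$, and $\HOM(X,Y)$ is the image of an idempotent $e\in\NH$. Let $G_k$ be the $\NH$-submodule generated by all diagrams with at most $k$ crossings. It is stable under $\dif$ and $T$.

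Let $\bar D_M$ be the thin cable of $D_M$, and let $\ell(M)$ be its number of crossings. Put $\NH_M=\bigotimes_u\NH_{m_u}$. This algebra acts at both ends of the bands. A crossing of two adjacent strands in a band slides along the band exactly, because the braid relations involved have no correction term. A dot slides modulo $G_{\ell(M)-1}$. So the actions of the two copies of $\NH_M$ on $\bar D_M$ agree modulo $G_{\ell(M)-1}$.

Every matching of $\bar X$ with $\bar Y$ arises in exactly one way from some $\bar D_M$ by permuting the strands within each band and then shuffling the bands at each letter. The resulting diagrams are reduced. Use them in Theorem \ref{thm-basis}, with the dots placed next to the permutations. Induction on $k$, using the sentence after that theorem and the sliding relations, shows that the basis elements with $\ell(M)\le k$ form a basis of $G_k$. Hence
\[
G_k/G_{k-1}\cong\bigoplus_{\ell(M)=k}\bigl(\NH\otimes_{\NH_M\otimes\NH_M^{\mathrm{op}}}\NH_M\bigr)\otimes\Lambda_\lambda .
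\]

Now $e\NH$ is the polynomial module, and $\mathrm{Pol}_m\otimes_{\NH_m}\mathrm{Pol}_m\cong\sym_m$ by composing a complete splitter with a complete merger. Applying $e$ therefore gives the free modules on the $D_M$. Symmetric polynomials slide along bands in the associated graded, so the formula for $\dif_t$ follows from Lemma \ref{lem-rules}.
\end{proof}

\begin{prop}\label{prop-vanish}
The complex $\gr_M$ is totally acyclic, for a suitable diagram $D_M$, in each of the following cases.
\begin{enumerate}
\item[(a)] Some non-divisible band has type $\eta'$ or $\epsilon'$.
\item[(b)] One of $X,Y$ is $\one_\lambda$ with $\lambda\in\X^*$, and some band is non-divisible.
\item[(c)] The rightmost letter of $Y$ that meets a non-divisible band is $\E_i^{(a)}$ with $p\mid a$.
\end{enumerate}
\end{prop}
\begin{proof}
By Lemma \ref{lem-lima}, it is enough to find a non-divisible band $u$ with $c_u=m_u$ in $\mathbb F_p$. Divisible bands contribute neither bubbles nor twists to other bands. Rotating by a half turn, reversing orientations and negating weights preserves the twists in Lemma \ref{lem-rules}. So we may assume that the band in (a) has type $\eta'$, and that $X=\one_\lambda$ in (b).

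For a band $u$ with both ends at the top, draw $D_M$ in three layers. First draw all bands except $u$ and those nested inside $u$. Next create $u$ at the position of its left end, and move its right leg across the bands that have exactly one end between the ends of $u$. Finally add the nested bands between the legs of $u$.

(a) Choose a non-divisible $u$ of type $\eta'$ with no other such band nested inside it. Its right leg points up and moves to the right, so its crossings contribute zero. A band to the right of $u$ in its $\F$-letter, or to the left of $u$ in its $\E$-letter, is nested inside $u$ and has type $\eta'$. It is therefore divisible, and the two mergers contribute zero. The third layer produces no bubbles, and all other bubbles reach either side of the diagram without crossing $u$. Only the cup remains, so $c_u=m_u$.

From now on assume that (a) does not apply. Then there are no bubble terms.

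(b) All non-divisible bands have type $\eta$. Let $u$ be the one whose left end is furthest to the left. Only divisible bands lie to the left of its cup. So the outer weight of the cup lies in $\X^*$, and the cup contributes $m_u$. The right leg of $u$ points down. A non-divisible band crossed by it has its left end between the ends of $u$, so it points up there, and the crossing contributes zero. A non-divisible band to the left of $u$ in its $\E$-letter, or to the right of $u$ in its $\F$-letter, would have its left end further left than that of $u$. So the mergers contribute zero, and $c_u=m_u$.

(c) Let $u$ be the rightmost non-divisible band in the given letter. It cannot have type $\eta$, by the choice of the letter, and type $\eta'$ is excluded. So it is an upward through-band. The merger contributes $-(a-m_u)=m_u$.

A non-divisible band that crosses $u$ has an end at the bottom to the right of $u$. It is a through-band or has type $\epsilon$. If it points up at the crossing, it passes from right to left. So all crossings contribute zero. A non-divisible band to the right of $u$ in its bottom letter would either end at the top to the right of $u$ or have type $\epsilon'$. Both are excluded, so the splitter contributes zero, and $c_u=m_u$.
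\end{proof}

Call a word \emph{divisible} if its source weight lies in $\X^*$ and all its thicknesses are multiples of $p$.

\begin{cor}\label{cor-pure}
Let $P$ be a divisible word, and let $Y$ be a word with the same source and target.
\begin{enumerate}
\item[(i)] If $Y$ is not divisible, then $\HOM(P,Y)$ and $\HOM(Y,P)$ are acyclic.
\item[(ii)] If $Y$ is divisible, then $\HOM(P,Y)$ is pure. A basis of its cohomology consists of the $D_M$ with all bands divisible, decorated by Lima Schur polynomials on the bands and by Lima Schur functions in the bubbles of each colour.
\end{enumerate}
\end{cor}
\begin{proof}
The cups and caps of $P$ are killed by $\dif_t$. Bending $P$ to the other side is thus an isomorphism of conic complexes, and we may assume $P=\one_\lambda$. By Proposition \ref{prop-vanish}(b), $\gr_M$ is totally acyclic unless all bands of $M$ are divisible. In case (i) there is no such matching. In case (ii) the listed elements are killed by $\dif_t$, because every local coefficient is a multiple of $p$. The quotient by their span has a finite filtration with totally acyclic subquotients, by Lemmas \ref{lem-lima} and \ref{lem-bubbles} and Corollary \ref{cor-sym}.
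\end{proof}

\section{The quantum Frobenius sequence}\label{sec-frob}
We now compute the cohomology of the thickness-$p$ calculus and deduce the two main theorems.

\subsection{The thickening functor}
Let $\cU^*$ be the $2$-category of Definition \ref{def-U} for the same quiver, with weight lattice $\X^*$, roots $p\alpha_i$ and coroots $\alpha_i^\vee/p$, and with all degrees multiplied by $p^2$. Write $\mathsf E_i,\mathsf F_i$ for its letters. Let $\cA\subset\dU$ be the conic $2$-subcategory on the weights in $\X^*$ and the words in $\E_i^{(p)},\F_i^{(p)}$, with all $2$-morphisms between them.

\begin{prop}\label{prop-theta}
There is an isomorphism of graded $2$-categories $\Theta:\cU^*\to\mH(\cA)$. It sends $\mathsf E_i,\mathsf F_i$ to $\E_i^{(p)},\F_i^{(p)}$, the dot to $y=e_p^p$, and $\tau,\eta,\epsilon$ to their versions of thickness $p$.
\end{prop}
\begin{proof}
These images are cocycles of the correct degrees, and they satisfy the zigzag relations.

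\emph{KLR relations.} On the polynomial representation, an upward word of length $k$ in $\cA$ is represented by $\sym_p^{\otimes k}$. The twists coming from \eqref{eq-vac} are multiples of $p$, so the cohomology is $\Bbbk[y_1,\dots,y_k]$. We compute the action of a thick crossing on it, taking $k=2$.

Setting all variables in the $r$th factor equal to $z_r$ gives a map $\sym_p^{\otimes2}\to\Bbbk[z_1^p,z_2^p]$ that kills the image of $\dif$. It sends $y_r$ to $z_r^{p^2}$, so it is injective on cohomology. It shows that the cocycles
\[
\prod_{r,r'}(x_r-x'_{r'}),\qquad e_p(x,x')^p,\qquad e_{2p}(x,x')^p
\]
have classes $y_1-y_2$, $y_1+y_2$ and $y_1y_2$. So a two-coloured crossing acts by $(y_1-y_2)^{d_{ji}}s$. A one-coloured crossing is $\sym_{2p}$-linear, and hence linear over symmetric polynomials in $y_1,y_2$. It sends $1$ to $0$ and $y_1=\pi_{(p^p)}$ to $1$, so it is the divided difference. We have recovered \eqref{eq-poly} in the variables $y_r$.

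The $2$-morphisms between upward words are the tensor product of a bubble-free part with $\Lambda_\lambda$. By Corollary \ref{cor-pure}, the cohomology of the bubble-free part is spanned by the thickened standard basis of the KLR algebra. These elements act on $\Bbbk[y_1,\dots,y_k]$ by linearly independent operators. The action is therefore faithful, and the KLR relations hold in $\mH(\cA)$.

\emph{Inversion relations.} For $i\ne j$, the thick $\sigma$ is an invertible cocycle. For $i=j$, apply Proposition \ref{prop-rankone}(ii) or (iii) with $a=b=p$ and $N=\lambda_i$. By Lemma \ref{lem-lima}, the terms with $0<j<p$ are contractible, and $V_{p,|N|}$ is the sum of an acyclic complex and the span of the $y^r$ with $r<|N|/p$. After the contractible summands are discarded, what remains is the image under $\Theta$ of the map in Definition \ref{def-U}. So this image is invertible, and $\Theta$ is a $2$-functor.

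\emph{Bijectivity.} The classes $\Theta(\eta')$ and $\Theta(\epsilon')$ form an adjunction, so they are nonzero. They lie in the lowest degree of their $\HOM$ spaces, so they are nonzero multiples of the thick $\eta'$ and $\epsilon'$. Thick bubbles are Giambelli determinants of thin ones \cite[Section 4]{KLMS}. Hence, as in \cite[Corollary 4.17]{Q2}, $\Theta(g_{i,l})$ is a nonzero multiple of
\[
\det(g_{i,lp-r+r'})_{1\le r,r'\le p}=\pi_{((lp)^p)} .
\]
By Corollary \ref{cor-sym} and Lemma \ref{lem-bubbles}, $\Theta$ is an isomorphism on bubble algebras. Between words of $\cA$, the matchings with all bands divisible are exactly the thickened thin matchings. Theorem \ref{thm-basis} and Corollary \ref{cor-pure}(ii) now show that $\Theta$ takes a basis to a basis.
\end{proof}

\subsection{The quotient by the small quantum group}
The inclusion $\cU\subset\dU$ is bijective on $\HOM$ spaces, so induction embeds $\D(\cU,\dif)$ fully faithfully in $\D(\dU,\dif)$.

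\begin{defn}
Let $\D_{(p)}(\dU)\subset\D(\dU,\dif)$ be the localizing subcategory generated by the words of $\cA$. Let $\cI$ be the localizing subcategory generated by the words that contain a thin letter. It is the two-sided ideal generated by all $\E_i\one_\lambda$ and $\F_i\one_\lambda$. Define $\D(\dU/\!/\cU)$ to be the Verdier quotient $\D(\dU,\dif)/\cI$, formed on enhancements, with the induced horizontal composition.
\end{defn}

\begin{lem}\label{lem-generate}
Every divisible word lies in $\D_{(p)}(\dU)$, and every other word lies in $\cI$. If $a=r+kp$ with $0\le r<p$, then $\E_i^{(a)}$ lies in the subcategory generated by $\E_i^r(\E_i^{(p)})^k$, and similarly for $\F_i^{(a)}$.
\end{lem}
\begin{proof}
If $p\nmid\dim V$, then $\Bbbk$ is a summand of $V\otimes V^*$, so $X$ lies in the subcategory generated by $X\otimes V$. Apply this to Proposition \ref{prop-rankone}(i). If $p\nmid a$, then $\E_i^{(a)}$ lies in the subcategory generated by $\E_i\E_i^{(a-1)}$. If $p\mid a$, then $V_{p,a}$ has a one-dimensional summand, so $\E_i^{(a)}$ is a summand of $\E_i^{(p)}\E_i^{(a-p)}$. The same arguments apply to $\F_i$. Finally, if $p\nmid\lambda_i$ for some $i$, then $\one_\lambda\in\cI$ by Proposition \ref{prop-rankone}(iv).
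\end{proof}

The last assertion of the lemma is the reduction in \cite[Theorem 4.12]{Q2}.

\begin{thm}\label{thm-main}
Let the Cartan matrix be symmetric, and let $p$ be any prime.
\begin{enumerate}
\item[(i)] The isomorphism $\Theta$ lifts to an equivalence of derived $2$-categories $\D(\cU^*,\dif_0)\simeq\D_{(p)}(\dU)$.
\item[(ii)] There is an orthogonal decomposition $\D(\dU,\dif)=\D_{(p)}(\dU)\oplus\cI$.
\item[(iii)] The weights outside $\X^*$ become zero in the quotient. After they are discarded, there is an equivalence of derived $2$-categories
\[
\D(\dU/\!/\cU)\simeq\D(\cU^*,\dif_0).
\]
\item[(iv)] The resulting functor of derived $2$-categories $\Fr:\D(\dU,\dif)\to\D(\cU^*,\dif_0)$ has kernel $\cI$ and preserves compact objects. It is split by the embedding in (i), to which it is both left and right adjoint. It satisfies
\[
\Fr(\E_i^{(a)}\one_\lambda)\cong
\begin{cases}\mathsf E_i^{(a/p)}\one_\lambda&\text{if }p\mid a\text{ and }\lambda\in\X^*,\\ 0&\text{otherwise},\end{cases}
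\]
and likewise for $\F_i^{(a)}\one_\lambda$.
\end{enumerate}
\end{thm}
\begin{proof}
Induction identifies $\D(\cA,\dif)$ with $\D_{(p)}(\dU)$. By Corollary \ref{cor-pure}(ii), Theorem \ref{thm-formal} applies to $\cA$. With Proposition \ref{prop-theta}, this proves (i).

By Corollary \ref{cor-pure}(i), the compact generators of $\D_{(p)}(\dU)$ and those of $\cI$ are orthogonal in both directions. So are the localizing subcategories they generate. Together these contain every word, by Lemma \ref{lem-generate}. This proves (ii).

By (ii), the composite $\D_{(p)}(\dU)\to\D(\dU,\dif)\to\D(\dU/\!/\cU)$ is an equivalence. Both arrows respect composition, so (iii) follows from (i).

Under these identifications $\Fr$ is the projection onto a direct factor. This gives all of (iv) except the value on $\E_i^{(kp)}\one_\lambda$ for $\lambda\in\X^*$. By Proposition \ref{prop-rankone}(i) and Lemma \ref{lem-lima}, $(\E_i^{(p)})^k$ is a direct sum of copies of $\E_i^{(kp)}$ in the derived category. The graded multiplicity is the quantum factorial $[k]!$ with degrees multiplied by $p^2$. This is also the multiplicity of $\mathsf E_i^{(k)}$ in $\mathsf E_i^k$. The Krull--Schmidt property of the Karoubi envelope of $\cU^*$ gives $\Fr(\E_i^{(kp)})\cong\mathsf E_i^{(k)}$. The case of $\F_i$ is the same.
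\end{proof}

For $\mathfrak{sl}_2$, part (i) contains \cite[Theorem 4.24]{Q2}. By adjointness, $\Fr$ is then the restriction functor of that theorem, which is thus a quotient functor and respects composition.

Let $\mathbb O_p=\mathbb Z[q^{\pm1}]/(1+q^2+\dots+q^{2p-2})$ be the Grothendieck ring of $p$-complexes. Let $\dot U_\rho$ be Lusztig's idempotented form for the root datum of $\cU^*$, specialized to $\mathbb O_p$ by $v\mapsto q^{p^2}$.

\begin{cor}\label{cor-K0}
The functor $\Fr$ induces a split surjection of $\mathbb O_p$-algebras
\[
K_0(\D^c(\dU,\dif))\longrightarrow K_0(\D^c(\cU^*,\dif_0)).
\]
The target contains $\dot U_\rho$. The class of every word is sent to the element of $\dot U_\rho$ that Lusztig's Frobenius formula assigns to the corresponding monomial in divided powers.
\end{cor}
\begin{proof}
Only the injectivity of $\dot U_\rho\to K_0(\D^c(\cU^*,\dif_0))$ remains. By Theorem \ref{thm-basis}, the indecomposable objects $P$ of the Karoubi envelope of $\cU^*$, up to shift, form a basis of $\dot U_\rho$. Let $L_P$ be the simple quotient of the module represented by $P$, with zero differential. Its value on each word is finite-dimensional. So $C\mapsto[\mathbf R\HOM(C,L_P)]$ is an antilinear map from the Grothendieck group to $\mathbb O_p$. It is a positive integer on $P$ and zero on the other basis elements. As $\mathbb O_p$ is torsion-free, the basis stays linearly independent.
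\end{proof}

\subsection{A Steinberg decomposition}
We finish by showing how $\D(\dU,\dif)$ is assembled from the two ends of \eqref{eq-sequence}. The next lemma is a higher-order form of the Serre complexes of \cite{KL2,Rou,KQ}.

\begin{lem}\label{lem-serre}
Let $i\ne j$ and $m=-a_{ij}<p$. Put $C_b=\E_i^{(p-b)}\E_j\E_i^{(b)}$. There is an exact sequence of $p$-DG modules
\[
0\to C_p\to C_{p-1}\to\dots\to C_0\to0,
\]
and there is a similar sequence for $\F$.
\end{lem}
\begin{proof}
Let $d:C_b\to C_{b-1}$ split a thin strand off the right letter, carry it across the $j$-strand with $p-1-m$ dots, and merge it into the left letter. The thin strand has total twist
\[
-(b-1)+m+(p-1-m)-(p-b)=0,
\]
and no other strand is twisted. So $d$ is a cocycle. Let $d':C_b\to C_{b+1}$ carry an undotted thin strand in the other direction.

In the polynomial representation, an element for $C_b$ can be viewed as a function $g(S)$ of the set $S\subset\{1,\dots,p\}$ of $i$-variables on the right letter. After the signs of the maps $d$ are adjusted,
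\[
(dg)(S)=\sum_{r\notin S}\frac{u(x_r)\,g(S\cup r)}{\prod_{r'\notin S\cup r}(x_r-x_{r'})},\qquad
(d'g)(S)=\sum_{r\in S}\frac{u'(x_r)\,g(S\setminus r)}{\prod_{r'\in S\setminus r}(x_r-x_{r'})}.
\]
Here $u(x)u'(x)=\pm x^{p-1-m}(x-z)^m$, where $z$ is the $j$-variable. In $d^2$, $d'^2$ and $dd'+d'd$, the terms involving two distinct indices cancel in pairs. So $d^2=d'^2=0$, and Lagrange interpolation gives
\[
dd'+d'd=\sum_{r=1}^p\frac{u(x_r)u'(x_r)}{\prod_{r'\ne r}(x_r-x_{r'})}=\pm1 .
\]
The representation is faithful, so the sequence is exact.

For $\F$, put the dots on $d'$ instead and rotate all diagrams. The identities above are unchanged, and the rotation of $d'$ is a cocycle by Lemma \ref{lem-rules}(iii).
\end{proof}

Fix $\lambda\in\X^*$ and $\kappa\in\X$. For $\nu\in\X^*$, let $\D_\nu\subset\one_\kappa\D(\dU,\dif)\one_\lambda$ be the localizing subcategory generated by the words $ZP$, where $P:\lambda\to\nu$ is a word of $\cA$ and $Z:\nu\to\kappa$ is thin. Write $\nu'\le\nu$ if $\nu-\nu'\in\sum_i\mathbb N\,p\alpha_i$.

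\begin{thm}\label{thm-steinberg}
\begin{enumerate}
\item[(i)] For generators $ZP$ and $Z'P'$ of $\D_\nu$, horizontal composition
\[
\HOM(Z,Z')\otimes_{\Lambda_\nu}\HOM(P,P')\longrightarrow\HOM(ZP,Z'P')
\]
is a quasi-isomorphism. Hence $\D_\nu\simeq\D(\one_\kappa\,\cU\one_\nu\otimes_{\Lambda_\nu}\one_\nu\cA\one_\lambda)$.
\item[(ii)] $\mathrm{Hom}(\D_\nu,\D_{\nu'})=0$ unless $\nu'\le\nu$.
\item[(iii)] If $p>-a_{ij}$ for all $i,j$, then the $\D_\nu$ generate $\one_\kappa\D(\dU,\dif)\one_\lambda$. They then form a semiorthogonal decomposition of it.
\end{enumerate}
\end{thm}
\begin{proof}
Let $ZP\in\D_\nu$ and $Z'P'\in\D_{\nu'}$ be generators. Bending $P$ to the top identifies $\HOM(ZP,Z'P')$ with $\HOM(Z,Z'Q)$, where $Q:\nu\to\nu'$ is a word of $\cA$. For $\nu=\nu'$ the map in (i) becomes
\begin{equation}\label{eq-product}
\HOM(Z,Z')\otimes_{\Lambda_\nu}\HOM(\one_\nu,Q)\longrightarrow\HOM(Z,Z'Q).
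\end{equation}
Both sides are $p$-DG functors of $Q$. By Proposition \ref{prop-theta} and the inversion relations, $Q$ is, up to homotopy, a summand of a sum of words of $\cA$ in which all $\F$-letters stand to the left of all $\E$-letters. We may assume that $Q$ itself has this form.

If a non-divisible band of a matching $M$ meets an $\E$-letter of $Q$, then $\gr_M$ is acyclic by Proposition \ref{prop-vanish}(c). In any other matching, each $\E$-letter of $Q$ is joined by a band of thickness $p$ to an $\F$-letter of $Q$, because $Z$ and $Z'$ are thin. This forces $\nu'\le\nu$ and proves (ii).

If $\nu=\nu'$, such a matching pairs off all the letters of $Q$. By Proposition \ref{prop-filt}, the map \eqref{eq-product} is injective, and its image is spanned by the decorated diagrams with no band from $Q$ to $Z$ or $Z'$. The cokernel is filtered by the remaining $\gr_M$, which are all acyclic. This proves (i).

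For (iii), Lemma \ref{lem-generate} reduces us to words whose letters have thickness $1$ or $p$. Let $L$ be a letter of thickness $p$ and $K$ a thin letter. We claim that $LK$ lies in the subcategory generated by $KL$ and thin words. Letters of thickness less than $p$ may be replaced by thin words, again by Lemma \ref{lem-generate}. There are four cases.
\begin{itemize}
\item For equal colours and equal orientations, $LK$ and $KL$ each generate the same subcategory as the letter of thickness $p+1$, by Proposition \ref{prop-rankone}(i).
\item For equal colours and opposite orientations, use the filtration in Proposition \ref{prop-rankone}(ii) or (iii).
\item For different colours and opposite orientations, $LK\cong KL$.
\item For different colours and equal orientations, use Lemma \ref{lem-serre}.
\end{itemize}
Now induct, first on the number of letters of thickness $p$, and then on the number of pairs in which such a letter stands to the left of a thin one.
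\end{proof}

\begin{rem}
If $p\le-a_{ij}$, there is no Serre relation in weight $p\alpha_i+\alpha_j$ with which to move $E_i^{(p)}$ past $E_j$. This is the reason for the hypothesis in (iii). It is not used in (i), in (ii), or in Theorem \ref{thm-main}.
\end{rem}

\end{document}
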